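\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,bm}
\usepackage[a4paper, left=3.5cm, right=3.5cm, top=4cm, bottom=4cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Se}{\mathcal{S}}
\newcommand{\de}{\partial}
\newcommand{\one}{\bm{1}}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\pa}[1]{\left(#1\right)}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\brak}[1]{\left\langle#1\right\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
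\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\title{Mean Field Limit and Fluctuations of\\ Point Vortices with Arbitrary Signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Convergence of inviscid point vortices with intensities of both signs to the solution of the 2-dimensional Euler equation is proved, at an algebraic rate, for random initial positions and any bounded vorticity, on the torus and on smooth simply connected domains. For smooth flows and independent initial data the rate is $N^{-1/2}$, and the fluctuations converge to a Gaussian solution of the linearised equation.
\end{abstract}

\section{Introduction}

This paper is about the derivation of the 2-dimensional Euler equation
\begin{equation}\label{euler}
\de_t\omega_t+u_t\cdot\nabla\omega_t=0,\qquad u_t=\nabla^\perp G\omega_t,
\end{equation}
where $G=(-\Delta)^{-1}$ and $\nabla^\perp=(\de_2,-\de_1)$, from a system of $N$ point vortices
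\begin{equation}\label{empirical}
\omega^N_t=\sum_{i=1}^N\xi_i\delta_{x_{i,t}},\qquad \xi_i=\frac{a_i}{N},
\end{equation}
whose intensities are allowed to have \emph{both signs}. This is the situation of Onsager's statistical theory \cite{onsager49}, and of any vortex discretisation of a flow in which the vorticity changes sign. The basic question is whether $\omega^N_t$ stays close to $\omega_t$ when the vortices are initially sampled at random, with no viscosity and no smoothing of the interaction.

For vortices of one sign the answer is known in a strong form. The modulated energy method of Duerinckx and Serfaty \cite{duerinckx,serfaty} gives a quantitative limit, which Rosenzweig \cite{rosenzweig} extended to bounded vorticities. Identical vortices can also be treated by relative entropy \cite{jabinwang} or by duality \cite{bdj}. These arguments rely either on the coercivity of the energy or on a cancellation between two nearby identical vortices, and a close pair of opposite vortices defeats both: its energy is very negative, and it travels very fast.

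The results for both signs are of a different nature. Goodman, Hou and Lowengrub \cite{ghl} treat smooth flows and vortices that start on a lattice. Hauray \cite{hauray} treats kernels less singular than the Biot-Savart one. Schochet \cite{schochet}, to whom the use of random initial positions in this problem goes back, obtains weak solutions on the torus by compactness, along subsequences and without a rate. Propagation of chaos is known in the presence of viscosity \cite{fhm}. Gaussian fluctuations have been obtained for viscous vortices \cite{wzz} and at equilibrium \cite{glr}. To our knowledge, neither a quantitative mean field limit nor a central limit theorem out of equilibrium was available for inviscid vortices of both signs with independent initial data.

Our starting point is the idea on which Grotto \cite{grotto}, following Flandoli \cite{flandoli} and Marchioro and Pulvirenti \cite{marchioro}, bases the construction of stationary solutions with Poissonian and white noise marginals. Whatever the intensities are, the vortex flow preserves the product Lebesgue measure. A fixed time estimate for independent uniform points, such as a bound on logarithms of their distances, therefore holds along the whole evolution, and it can be used to control the nonlinearity, written as a double integral off the diagonal. In \cite{grotto} the positions are exactly uniform. We apply the same idea to laws that are very far from uniform, with relative entropy of order $N$, or even $o(N^2)$.

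This is possible for the following reason. With both signs, the modulated energy fails to be coercive by an amount
\begin{equation*}
\sum_{i=1}^N\xi_i^2\log\frac{1}{d_i},
\end{equation*}
where $d_i$ is the distance from $x_i$ to the nearest vortex or to the boundary, and this turns out to be the only quantity that has to be controlled. The sum of logarithms has exponential moments under Lebesgue measure, so it is bounded by the entropy of the initial law, up to a term of order $N\log N$. The factor $\xi_i^2\sim N^{-2}$ then makes an entropy of order $N$ negligible.

Our main results are the mean field limit for every bounded vorticity, with an algebraic rate, and the central limit theorem around every smooth flow. Intensities may be as large as $o((N\log N)^{-1/2})$. Up to the logarithm, this is the whole range below the scaling $N^{-1/2}$ at which \cite{flandoli,grotto} find white noise. The deterministic tools are borrowed: the modulated energy and its stress tensor identity come from \cite{duerinckx,serfaty}, and smearing charges up to the nearest neighbour goes back to Onsager \cite{onsager39} and is used for the two-component plasma in \cite{gunsonpanta,lsz}. What is new is their combination with the invariance of Lebesgue measure, which takes the place of the sign condition.

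Two questions are left aside. We do not treat the whole plane, where Lebesgue measure is infinite and neutral pairs can travel arbitrarily far (\emph{cf.} \cite{godard}). Moreover, our estimates concern the vorticity: they identify the separate densities of positive and negative vortices when these do not overlap initially, but not in general.

\section{Preliminaries and Main Result}

Throughout, $D$ is either the torus $\T^2=\R^2/\Z^2$ or a bounded simply connected planar domain with smooth boundary, scaled so that $|D|=1$. On the torus, conditions involving $\de D$ are void and $\dist(x,\de D)=\infty$. We write $\norm{\cdot}_p$ for the norm of $L^p(D)$ and $\brak{\cdot,\cdot}$ for the coupling of measures and functions. Our space of test functions is
\begin{equation*}
V=\{\phi\in C^2(\bar D):\ \phi=0\text{ on }\de D\},
\end{equation*}
with the $C^2$ norm; on the torus we require $\int\phi=0$ instead. We fix $M>0$, a bound for the vorticity. Constants $C$ may depend on $D$ and $M$, and on other parameters only where we say so. They never depend on $N$ or on the intensities.

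\subsection{Point Vortices and Euler's Equation}

Let $G(x,y)$ be the Green function of $-\Delta$, with Dirichlet conditions or, on the torus, with zero average. Thus $-\Delta G\mu=\mu-c_D\int\mu$, where $c_D=1$ on the torus and $c_D=0$ otherwise. Near the diagonal we write
\begin{equation*}
G(x,y)=g(x-y)+\gamma(x,y),\qquad g(z)=-\frac1{2\pi}\log|z|,
\end{equation*}
with $\gamma$ smooth and symmetric. Both $G$ and $x\mapsto\gamma(x,x)$ are square integrable. We use the standard elliptic estimates
\begin{gather}
\norm{\nabla Gw}_{W^{1,q}}\le Cq\norm{w}_\infty\quad(2\le q<\infty),\qquad \norm{Gw}_{C^{2,1/2}}\le C\norm{w}_{C^{1/2}},\label{elliptic}\\
\norm{\nabla G\div F}_q\le C_q\norm{F}_q\quad(1<q<\infty).\label{elliptic2}
\end{gather}

For $\omega_0\in L^\infty(D)$, equation (\ref{euler}) has a unique bounded solution \cite{yudovich}. It is given by $\omega_t=\omega_0\circ X_t^{-1}$, where the flow $X_t$ of $u$ consists of measure preserving homeomorphisms of $\bar D$. If $\omega_0\in C^\infty(\bar D)$, then $\omega$ is smooth on $[0,\infty)\times\bar D$, see \cite{kato,marchioro}.

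The point vortex system is
\begin{equation}\label{vortices}
\dot x_i=\sum_{j\neq i}\xi_j\nabla_x^\perp G(x_i,x_j)+\xi_i\nabla^\perp_x\gamma(x_i,x_i),
\end{equation}
where the last term vanishes on the torus. We denote by $u^N_t=\nabla^\perp G\omega^N_t$ its velocity field. The following is proved in \cite{durr} and \cite{grotto} for the torus, and in \cite{donati} for bounded domains.

\begin{prop}[D\"urr-Pulvirenti, Donati]\label{prop:flow}
For any nonzero intensities $\xi_1,\dots,\xi_N$ and Lebesgue almost every initial position in $D^N$, system (\ref{vortices}) has a unique global smooth solution, along which the vortices meet neither each other nor $\de D$. The resulting flow $\Phi_t$ preserves Lebesgue measure on $D^N$.
\end{prop}

From now on $N\ge2$ and
\begin{equation}\label{size}
\xi_i=\frac{a_i}{N},\qquad 0<|a_i|\le A,\qquad A\ge1.
\end{equation}

\subsection{Double Integrals off the Diagonal}

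Fix distinct points $x_1,\dots,x_N\in D$ and a function $w$ with $\norm{w}_\infty\le M$. Set
\begin{equation*}
\mu=\omega^N-w,\qquad h=G\mu,\qquad h_i(x)=h(x)-\xi_ig(x-x_i).
\end{equation*}
The function $h_i$ is of class $C^1$ near $x_i$, and (\ref{vortices}) can be rewritten as
\begin{equation}\label{vortices2}
\dot x_i=\nabla^\perp Gw(x_i)+\nabla^\perp h_i(x_i).
\end{equation}

\begin{defi}\label{defi:energy}
The \emph{modulated energy} and the \emph{nonlinear term} against a continuous vector field $v$ are
\begin{equation*}
\F(w)=\sum_i\xi_ih_i(x_i)-\int_Dwh,\qquad Q(v)=\sum_i\xi_iv(x_i)\cdot\nabla h_i(x_i)-\int_Dw\,v\cdot\nabla h.
\end{equation*}
\end{defi}

These are the integrals of $G(x,y)$ and $v(x)\cdot\nabla_xG(x,y)$ against $\mu\otimes\mu$, with $G$ replaced by $\gamma$ on the diagonal. On the torus, $Q$ is thus the double integral of the weak vorticity formulation used in \cite{schochet,flandoli,grotto}, evaluated at $\mu$. With $\psi=Gw$ we have
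\begin{equation}\label{expanded}
\F(w)=\sum_{i\ne j}\xi_i\xi_jG(x_i,x_j)+\sum_i\xi_i^2\gamma(x_i,x_i)-2\sum_i\xi_i\psi(x_i)+\int_Dw\psi.
\end{equation}
Note that $\F(w)$ is not bounded below.

\subsection{Main Results}

Let the intensities and the initial positions be random. We assume that, conditionally on the intensities, the positions have a density $f^N$ on $D^N$, and that the \emph{entropy per vortex}
\begin{equation*}
\kappa=\frac1N\,\EE\int_{D^N}f^N\log f^N\ \ge0
\end{equation*}
is finite. By Proposition \ref{prop:flow} the dynamics is then almost surely global. Given $\omega_0$ with $\norm{\omega_0}_\infty\le M$, let $\F_0$ be the modulated energy $\F(\omega_0)$ of the initial configuration, and put
\begin{equation}\label{eps}
\eps=\EE|\F_0|+\frac{A^2(\log N+\kappa)}{N}.
\end{equation}

\begin{thm}\label{thm:main}
Let $T>0$ and $1\le p<2$. There are $C,\theta>0$, depending only on $D,M,T,p$, such that if $\eps\le1$ then
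\begin{equation}\label{mainbound}
\sup_{t\le T}\EE\norm{u^N_t-u_t}_p^2+\pa{\EE\sup_{t\le T}\norm{\omega^N_t-\omega_t}_{V^*}}^2\le C\eps^\theta.
\end{equation}
If $\nabla u$ is bounded on $[0,T]\times D$, one can take $\theta=1$, with $C$ depending also on that bound.
\end{thm}

No independence is required. For instance, placing one vortex uniformly in each of $N$ cells of equal area, with deterministic intensities, gives $\kappa=\log N$. The case of main interest is the following.
\begin{itemize}
\item[(I)] The pairs $(a_i,x_{i,0})$ are independent with law $\rho=\varrho(a,x)\,\nu(da)\,dx$. Here $\nu$ is a probability measure on $[-A,A]\setminus\{0\}$, each $\varrho(a,\cdot)$ is a probability density bounded by $K$, and $\int a\varrho(a,x)\nu(da)=\omega_0(x)$.
\end{itemize}
Every bounded $\omega_0\neq0$ can be sampled in this way: draw $x$ with density $|\omega_0|/\norm{\omega_0}_1$ and set $a=\norm{\omega_0}_1\sgn\omega_0(x)$. We denote this particular law by $\rho[\omega_0]$.

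\begin{cor}\label{cor:iid}
Under (I) it holds $\eps\le C_KA^2\log N/N$. If $\rho=\rho[\omega_0]$, then for all $t\geq0$ and $k\ge 1$ the law of $(a_i,x_{i,t})_{i\le k}$ converges weakly to $\rho[\omega_t]^{\otimes k}$ as $N\to\infty$.
\end{cor}

To describe fluctuations, suppose that $\omega$ is smooth. The linearised Euler equation and its adjoint are
\begin{align}
\de_t\zeta+u\cdot\nabla\zeta+\nabla^\perp G\zeta\cdot\nabla\omega&=0,\label{linear}\\
\de_s\phi_s+u_s\cdot\nabla\phi_s+G(\nabla^\perp\phi_s\cdot\nabla\omega_s)&=0.\label{adjoint}
\end{align}
With final datum $\phi_t=\phi\in V$, equation (\ref{adjoint}) is equivalent to
\begin{equation*}
\phi_s\circ X_s=\phi\circ X_t+\int_s^tG(\nabla^\perp\phi_r\cdot\nabla\omega_r)\circ X_r\,dr.
\end{equation*}
By (\ref{elliptic}) this is a linear Volterra equation in $V$ with bounded coefficients. It therefore has a unique solution, and
\begin{equation}\label{adjointbound}
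\norm{\phi_s}_V\le C_{\omega,T}\norm{\phi}_V,\qquad 0\le s\le t\le T.
\end{equation}
We set $S_t\phi=\phi_0$. The solution of (\ref{linear}) with initial datum $\zeta_0$ is defined by $\brak{\zeta_t,\phi}=\brak{\zeta_0,S_t\phi}$.

\begin{thm}\label{thm:clt}
Assume (I), with $\rho$ independent of $N$ and $\omega_0\in C^\infty(\bar D)$, and let $\zeta^N_t=\sqrt N(\omega^N_t-\omega_t)$. For every $T>0$ there is $C$, independent of $N$, such that
\begin{equation}\label{cltbound}
\EE\sup_{t\le T}\sup_{\norm{\phi}_V\le1}\abs{\brak{\zeta^N_t,\phi}-\brak{\zeta^N_0,S_t\phi}}\le\frac{C\log N}{\sqrt N},\qquad \EE\sup_{t\le T}\norm{\zeta^N_t}_{V^*}\le C.
\end{equation}
As $N\to\infty$, the finite dimensional distributions of $\brak{\zeta^N_t,\phi}$, indexed by $t$ and $\phi$, converge to those of the solution of (\ref{linear}) whose initial datum is the centred Gaussian field with covariance
\begin{equation*}
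\EE\brak{\zeta_0,\phi}\brak{\zeta_0,\phi'}=\int a^2\phi(x)\phi'(x)\,d\rho(a,x)-\brak{\omega_0,\phi}\brak{\omega_0,\phi'}.
\end{equation*}
\end{thm}

The field $\zeta_0$ is a white noise of intensity $\int a^2\varrho(a,x)\nu(da)$, with a rank one correction due to the fixed number of vortices. In particular, the rate $N^{-1/2}$ is optimal.

\begin{rmk}
The conditions under which $\eps\to0$ are close to sharp. Concerning $A$, take uniform positions and independent symmetric signs $a_i=\pm\sqrt N$. Then $\omega_0=0$, while $\omega^N_0$ converges to white noise.

Concerning $\kappa$, the condition $\kappa=o(N)$ cannot be replaced by $\kappa=O(N)$. Sample $N-2$ vortices from a vorticity whose velocity is $u_0'\ne u_0$. Add a randomly placed pair with $a=\pm1$, at a distance of order $\exp(-\pi N^2\norm{u_0'-u_0}_2^2)$. The energy of the pair cancels the macroscopic discrepancy in (\ref{expanded}). Hence $\EE|\F_0|\to0$ and $\kappa=O(N)$, although $u^N_0\to u_0'$.
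\end{rmk}

The proofs proceed in three steps. We first bound $\F$ and $Q$, for any configuration, in terms of a positive energy and of nearest neighbour distances. We then control those distances along the flow by invariance of Lebesgue measure. Finally, we apply Gr\"onwall's lemma, with a mollified reference flow when $u$ is not Lipschitz.

\section{Estimates for Finitely Many Vortices}

For a configuration $x=(x_1,\dots,x_N)$ of distinct points, define
\begin{gather*}
d_i=\min\Big\{1,\ \dist(x_i,\de D),\ \min_{j\ne i}|x_i-x_j|\Big\},\\
L(x)=\sum_i\log\frac1{d_i},\qquad \Se=\frac{A^2}{N}\pa{\log N+\frac{L(x)}{N}}.
\end{gather*}
Observe that $\sum_i\xi_i^2\le A^2/N\le2\Se$.

\subsection{Smearing the Vortices}

Let $r_i=d_i/(4N)$ and $B_i=B(x_i,r_i)$. These discs have disjoint closures contained in $D$. We write $[f]_i$ for the average of $f$ over $B_i$, and we set
\begin{equation*}
\tilde\omega^N=\sum_i\xi_i\frac{\one_{B_i}}{|B_i|},\qquad H=G(\tilde\omega^N-w),\qquad \En(w)=\int_D|\nabla H|^2.
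\end{equation*}
The function $\tilde\omega^N$ does not depend on $w$, so that
\begin{equation}\label{triangle}
\abs{\En(w)^{1/2}-\En(w')^{1/2}}\le\norm{\nabla G(w-w')}_2.
\end{equation}

\begin{prop}\label{prop:smearing}
For every configuration and every $w$ with $\norm{w}_\infty\le M$,
\begin{gather}
\norm{\nabla h-\nabla H}_p\le C_pAN^{-1/p}\qquad(1\le p<2),\label{fieldbound}\\
\abs{\En(w)-\F(w)}\le C\Se.\label{energybound}
\end{gather}
If $v$ is Lipschitz, divergence free and tangent to $\de D$, then
\begin{equation}\label{qbound}
|Q(v)|\le2\norm{\nabla v}_\infty\En(w)+C\pa{\norm{v}_\infty+\norm{\nabla v}_\infty}\frac{A^2}{N}.
\end{equation}
\end{prop}

\begin{proof}
Let $g_r$ be the convolution of $g$ with the uniform probability on $B(0,r)$. It coincides with $g$ outside that disc, and inside it
\begin{equation*}
g_r(z)=\frac1{2\pi}\pa{\log\frac1r+\frac12-\frac{|z|^2}{2r^2}}.
\end{equation*}
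The function $k_i=(g-g_{r_i})(\cdot-x_i)$ is nonnegative, vanishes with its gradient outside $B_i$, and satisfies
\begin{equation*}
-\Delta k_i=\delta_{x_i}-\frac{\one_{B_i}}{|B_i|},\qquad \int k_i=\frac{r_i^2}{8},\qquad |\nabla k_i(x)|\le\frac1{2\pi|x-x_i|}.
\end{equation*}
With the constant $m=c_D\sum_i\xi_ir_i^2/8$, it follows that
\begin{equation}\label{handH}
h=H+\sum_i\xi_ik_i-m\ \text{ in }D,\qquad h_i=H-\xi_ig_{r_i}(\cdot-x_i)-m\ \text{ in }B_i.
\end{equation}
Since the discs are disjoint,
\begin{equation*}
\norm{\nabla h-\nabla H}_p^p\le C_p\sum_i|\xi_i|^pr_i^{2-p}\le C_p\frac{A^p}{N},
\end{equation*}
which is (\ref{fieldbound}).

In $B_i$ we have $\Delta h_i=w+c_D\int\mu$, so $|\Delta h_i|\le A+2M\le CA$ there. For $f\in W^{2,3}(B_i)$, Green's formula and density of smooth functions give
\begin{equation*}
[f]_i-f(x_i)=\int k_i\,\Delta f,\qquad [\nabla f]_i-\nabla f(x_i)=-\int\nabla k_i\,\Delta f.
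\end{equation*}
As $\norm{\nabla k_i}_1\le r_i$, we deduce
\begin{equation}\label{meanvalue}
\abs{[h_i]_i-h_i(x_i)}\le CAr_i^2,\qquad \abs{[\nabla h_i]_i-\nabla h_i(x_i)}\le CAr_i.
\end{equation}

Let us turn to the energy. We have $\En(w)=\sum_i\xi_i[H]_i-\int wH$. Inserting (\ref{handH}) and subtracting $\F(w)$,
\begin{align*}
\En(w)-\F(w)&=\frac1{2\pi}\sum_i\xi_i^2\pa{\log\frac1{r_i}+\frac14}\\
&\quad+\sum_i\xi_i\pa{[h_i]_i-h_i(x_i)+\int wk_i}+m\int\mu.
\end{align*}
The first line is at most $C\Se$, because $\log(1/r_i)=\log(4N)+\log(1/d_i)$. By (\ref{meanvalue}), the second line is bounded in absolute value by $CA\sum_i|\xi_i|r_i^2\le CA^2/N^2$. This proves (\ref{energybound}).

As for the nonlinear term, note that $H\in W^{2,q}(D)$ for all $q<\infty$ and $\int v\cdot\nabla H=0$. Moreover $v\cdot\nabla H=0$ on $\de D$, since $H$ vanishes there and $v$ is tangent. Integrating by parts,
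\begin{align*}
\tilde Q&:=\int(\tilde\omega^N-w)\,v\cdot\nabla H=-\int\Delta H\,v\cdot\nabla H\\
&=\int\nabla v:(\nabla H\otimes\nabla H)+\frac12\int v\cdot\nabla|\nabla H|^2.
\end{align*}
The last integral vanishes, hence $|\tilde Q|\le\norm{\nabla v}_\infty\En(w)$. Since $\nabla g_r$ is odd, (\ref{handH}) gives $[\nabla H]_i=[\nabla h_i]_i$, and therefore
\begin{align*}
Q(v)-\tilde Q&=\sum_i\xi_iv(x_i)\cdot\pa{\nabla h_i(x_i)-[\nabla h_i]_i}-\sum_i\xi_i\int w\,v\cdot\nabla k_i\\
&\quad-\sum_i\xi_i\big[(v-v(x_i))\cdot\nabla H\big]_i.
\end{align*}
By (\ref{meanvalue}), the first two sums are bounded by $CA\norm{v}_\infty\sum_i|\xi_i|r_i\le C\norm{v}_\infty A^2/N$. For the third one we use $r_i[|\nabla H|]_i\le\norm{\nabla H}_{L^2(B_i)}$, the Cauchy-Schwarz inequality and disjointness of the discs. They give the bound
\begin{equation*}
\norm{\nabla v}_\infty\Big(\sum_i\xi_i^2\Big)^{1/2}\En(w)^{1/2}\le\norm{\nabla v}_\infty\pa{\En(w)+\frac{A^2}N},
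\end{equation*}
and (\ref{qbound}) follows.
\end{proof}

The signs of the intensities played no role above. We now let the vortices move, and compare them with an approximate solution of (\ref{euler}). A subscript $t$ on $\F,\En,\Se,Q$ refers to the configuration and the reference function at time $t$.

\begin{prop}\label{prop:stability}
Let $w_t$, $t\in[0,T]$, be weakly continuous with $\norm{w_t}_\infty\le M$, and put $v_t=\nabla^\perp Gw_t$. Assume that, in the sense of distributions in $D$,
\begin{equation*}
\de_tw+\div(vw+f)=0,\qquad \norm{\nabla v_t}_\infty\le\Lambda,\qquad \norm{f_t}_\infty\le b.
\end{equation*}
Then along any global solution of (\ref{vortices}), for $0\le s\le t\le T$,
\begin{equation}\label{stability}
\En_t(w)\le C\Se_t+Ce^{(4\Lambda+1)(t-s)}\pa{|\F_s(w)|+\int_s^t\pa{b^2+(1+\Lambda)\Se_r}dr}.
\end{equation}
\end{prop}

\begin{proof}
Let $\psi=Gw$ and $J=vw+f$. The gradient $\nabla\psi$ is jointly continuous. By (\ref{elliptic2}), $\psi$ is Lipschitz in time with values in $W^{1,3}(D)$, and
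\begin{equation*}
\de_t\psi(x)=\int\nabla_yG(x,y)\cdot J(y)\,dy,\qquad \frac{d}{dt}\int w\psi=2\int\nabla\psi\cdot J.
\end{equation*}
Thus (\ref{expanded}) is Lipschitz in time. Its gradient with respect to $x_i$ is $2\xi_i\nabla h_i(x_i)$. By (\ref{vortices2}), $\nabla h_i(x_i)\cdot\dot x_i=\nabla h_i(x_i)\cdot v(x_i)$, so for almost every $t$
\begin{equation*}
\frac{d}{dt}\F_t(w)=2\sum_i\xi_i\nabla h_i(x_i)\cdot\dot x_i-2\int\nabla h\cdot J=2Q_t(v_t)-2\int f\cdot\nabla h.
\end{equation*}
By (\ref{fieldbound}) with $p=1$,
\begin{equation*}
2\abs{\int f\cdot\nabla h}\le2b\pa{\En_t(w)^{1/2}+\frac{CA}N}\le\En_t(w)+2b^2+C\Se_t.
\end{equation*}
The field $v$ is bounded by $C$ and tangent to $\de D$. Using (\ref{qbound}) and then (\ref{energybound}), we obtain
\begin{equation*}
\frac d{dt}\F_t(w)\le(4\Lambda+1)\F_t(w)+2b^2+C(1+\Lambda)\Se_t.
\end{equation*}
Gr\"onwall's lemma and a second use of (\ref{energybound}) conclude the proof.
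\end{proof}

\subsection{Nearest Neighbours along the Flow}

It remains to control $\Se_t$. The next estimate is the only place where the invariance of Lebesgue measure is used.

\begin{prop}\label{prop:entropy}
There is $C_D$, depending only on $D$, such that for all nonzero intensities and all $t\ge0$
\begin{equation}\label{expmoment}
\int_{D^N}e^{L(\Phi_tx)/4}\,dx\le(C_DN)^N.
\end{equation}
As a consequence, for the random initial data of Theorem \ref{thm:main},
\begin{equation}\label{selfenergy}
\sup_{t\ge0}\EE\,\Se_t\le\frac{CA^2(\log N+\kappa)}{N}\le C\eps.
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{prop:flow} it suffices to prove (\ref{expmoment}) at $t=0$. Define $d_i^-$ and $d_i^+$ as $d_i$, but using only the vortices $j<i$ and $j>i$, respectively. Both are at most 1, so $d_i=\min(d_i^-,d_i^+)\ge d_i^-d_i^+$. By the Cauchy-Schwarz inequality and symmetry,
\begin{equation*}
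\int_{D^N}e^{L/4}\,dx\le\int_{D^N}\prod_i(d_i^-)^{-1/2}\,dx.
\end{equation*}
The $i$-th factor depends only on $x_1,\dots,x_i$, and
\begin{equation*}
\int_D(d_i^-)^{-1/2}dx_i\le\int_D\Big(1+\dist(y,\de D)^{-1/2}+\sum_{j<i}|y-x_j|^{-1/2}\Big)dy\le C_DN.
\end{equation*}
Integrating in the order $x_N,x_{N-1},\dots,x_1$ yields (\ref{expmoment}).

Now condition on the intensities, and apply the entropy inequality
\begin{equation*}
\int Ff^N\le\int f^N\log f^N+\log\int e^F
\end{equation*}
to $F=L\circ\Phi_t/4$. Taking expectations gives $\EE L(\Phi_tx)\le4N\kappa+4N\log(C_DN)$, from which (\ref{selfenergy}) follows.
\end{proof}

\section{Proof of the Main Results}

In this section constants may also depend on $T$ and $p$. We write
\begin{equation*}
e(t)=\EE\,\En_t(\omega).
\end{equation*}
We bound $e(t)$ first for Lipschitz velocities and then in general, and deduce Theorem \ref{thm:main}. The last paragraph deals with independent data and fluctuations.

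\subsection{Lipschitz Velocities}

Suppose that $\norm{\nabla u_t}_\infty\le\Lambda$ on $[0,T]$. Proposition \ref{prop:stability} applies with $w=\omega$, $f=0$ and $s=0$. Taking expectations and using (\ref{selfenergy}),
\begin{equation}\label{lipschitzcase}
\sup_{t\le T}e(t)\le C_\Lambda\,\eps.
\end{equation}
This bound does not require $\eps\le1$.

\begin{rmk}
The same estimates show that very few initial positions are exceptional. Fix the intensities and $\lambda>0$. By (\ref{expmoment}) and the inequalities of Jensen and Markov,
\begin{equation*}
\frac1T\int_0^TL(\Phi_tx)\,dt\le4N\log(C_DN)+4\lambda
\end{equation*}
outside a subset of $D^N$ of measure at most $e^{-\lambda}$. For all the other initial positions, (\ref{stability}) and (\ref{fieldbound}) give
\begin{equation*}
\int_0^T\norm{u^N_t-u_t}_p^2\,dt\le C_\Lambda\pa{|\F_0|+\frac{A^2\log N}{N}+\frac{A^2\lambda}{N^2}}.
\end{equation*}
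For bounded $A$, one may take any $\lambda=o(N^2)$.
\end{rmk}

\subsection{Bounded Vorticities}

When $\omega$ is only bounded, we use a mollification of it as the reference flow.

\begin{lem}\label{lem:mollify}
For every $0<\delta\le1/3$ there are $w,f$ satisfying the hypotheses of Proposition \ref{prop:stability} with
\begin{equation*}
\Lambda=C_0\log\frac1\delta,\qquad b=C_0\delta^{1/2},\qquad \norm{\nabla G(w_t-\omega_t)}_2\le C_0\delta,
\end{equation*}
where $C_0\ge 1$ depends only on $D$ and $M$.
\end{lem}

\begin{proof}
If $D$ has a boundary, extend $\omega$ and $u\omega$ by zero. Since $\omega$ is transported by $X_t$, the equation $\de_t\omega+\div(u\omega)=0$ holds on the whole plane. Let $\chi_\delta$ be a standard mollifier supported in $B(0,\delta)$, and define on $D$
\begin{equation*}
w=\chi_\delta\ast\omega,\qquad v=\nabla^\perp Gw,\qquad f=\chi_\delta\ast(u\omega)-vw.
\end{equation*}
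Then $\norm{w}_\infty\le M$ and $\de_tw+\div(vw+f)=0$. Moreover $\omega-w=\div F$, where
\begin{equation*}
F(x)=\int_0^1\int\chi_\delta(z)\,z\,\omega(x-sz)\,dz\,ds,\qquad \norm{F}_\infty\le M\delta.
\end{equation*}
By (\ref{elliptic2}), $\norm{u-v}_2\le\norm{u-v}_4\le C\delta$. By (\ref{elliptic}), $u$ and $v$ are bounded in $W^{1,4}\subset C^{1/2}$. Hence
\begin{equation*}
\norm{u-v}_\infty\le C\norm{u-v}_4^{1/2}\norm{u-v}_{W^{1,4}}^{1/2}\le C\delta^{1/2},
\end{equation*}
and for $x\in D$
\begin{equation*}
|f(x)|=\abs{\int_D\chi_\delta(x-y)\,\omega(y)\,(u(y)-v(x))\,dy}\le C\delta^{1/2}.
\end{equation*}
Finally, we compare $\nabla v(x)$ with its average over $D\cap B(x,\delta^2)$. Using (\ref{elliptic}) and $\norm{w}_{C^{1/2}}\le C/\delta$, we get for any $q\ge2$
\begin{equation*}
\norm{\nabla v}_\infty\le C\pa{\delta^{-4/q}\norm{\nabla v}_q+\delta\norm{\nabla v}_{C^{1/2}}}\le C(q\delta^{-4/q}+1).
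\end{equation*}
The choice $q=2\log(1/\delta)$ concludes the proof.
\end{proof}

\begin{prop}\label{prop:yudovich}
There is $\theta\in(0,1]$, depending only on $D,M,T$, such that $\sup_{t\le T}e(t)\le C\eps^\theta$ whenever $\eps\le1$.
\end{prop}

\begin{proof}
Let $\tau=1/(16C_0)$. Suppose that $e(s)\le C_1\beta$ for some $s$ and some $\beta\in[\eps,1]$. Take $w$ from Lemma \ref{lem:mollify} with $\delta=\beta/3$. By (\ref{energybound}), (\ref{triangle}) and (\ref{selfenergy}),
\begin{equation*}
\EE|\F_s(w)|\le2e(s)+C\delta^2+C\eps\le C(1+C_1)\beta.
\end{equation*}
For $s\le t\le s+\tau$ we have $e^{(4\Lambda+1)(t-s)}\le C\delta^{-1/4}$. Taking expectations in (\ref{stability}) and using (\ref{triangle}) once more,
\begin{equation*}
e(t)\le C(1+C_1)\,\beta^{3/4}\log\frac3\beta\le C(1+C_1)\,\beta^{1/2}.
\end{equation*}
At the initial time, $e(0)\le C\eps$ by (\ref{energybound}) and (\ref{selfenergy}). We iterate the previous estimate with $\beta=\eps,\eps^{1/2},\eps^{1/4},\dots$, and obtain the statement with $\theta=2^{-\lceil T/\tau\rceil}$.
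\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.]
By Proposition \ref{prop:yudovich} we have $e(t)\le C\eps^\theta$ on $[0,T]$. In the Lipschitz case this holds with $\theta=1$, by (\ref{lipschitzcase}). From now on $w=\omega$, so that $\mu_t=\omega^N_t-\omega_t$ and $u^N_t-u_t=\nabla^\perp h_t$. By (\ref{fieldbound}),
\begin{equation}\label{lpbound}
\EE\norm{\nabla h_t}_p^2\le2e(t)+\frac{CA^2}{N}\le C\eps^\theta,
\end{equation}
which bounds the first term of (\ref{mainbound}).

For the second term, let $\phi$ be of class $C^1$ on $[0,T]\times\bar D$, with $\phi_t\in V$ for every $t$. By (\ref{euler}) and (\ref{vortices2}),
\begin{equation*}
\frac d{dt}\brak{\mu,\phi}=\brak{\mu,\de_t\phi+u\cdot\nabla\phi}+\sum_i\xi_i\nabla\phi(x_i)\cdot\nabla^\perp h_i(x_i).
\end{equation*}
Since $\nabla\phi\cdot\nabla^\perp h_i=-\nabla^\perp\phi\cdot\nabla h_i$, Definition \ref{defi:energy} turns this into
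\begin{equation}\label{weakform}
\frac d{dt}\brak{\mu,\phi}=\brak{\mu,\de_t\phi+u\cdot\nabla\phi}-\int\omega\,\nabla^\perp\phi\cdot\nabla h-Q(\nabla^\perp\phi).
\end{equation}
The field $\nabla^\perp\phi$ is Lipschitz, divergence free and tangent to $\de D$, so (\ref{qbound}) applies to it.

Take $\phi$ independent of time, with $\norm{\phi}_V\le1$. The function $u\cdot\nabla\phi$ is bounded in $W^{1,3}$, vanishes on $\de D$, and has zero average. Therefore $\brak{\mu,u\cdot\nabla\phi}=\int\nabla h\cdot\nabla(u\cdot\nabla\phi)$, and similarly $\brak{\mu_0,\phi}=\int\nabla h_0\cdot\nabla\phi$. Integrating (\ref{weakform}) in time,
\begin{equation*}
\sup_{t\le T}\norm{\mu_t}_{V^*}\le C\norm{\nabla h_0}_1+C\int_0^T\pa{\norm{\nabla h_t}_{3/2}+\En_t(\omega)+\frac{A^2}N}dt.
\end{equation*}
By (\ref{lpbound}), applied with exponents $1$ and $3/2$, the expectation of the right-hand side is at most $C\eps^{\theta/2}$. This concludes the proof.
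\end{proof}

\subsection{Independent Data and Fluctuations}

\begin{proof}[Proof of Corollary \ref{cor:iid}.]
Under (I) we have $f^N=\prod_i\varrho(a_i,x_i)\le K^N$, hence $\kappa\le\log K$. Let $\psi=G\omega_0$. For $z=(a,x)$ and $z'=(a',x')$ define
\begin{equation*}
q(z,z')=aa'G(x,x')-a\psi(x)-a'\psi(x')+\int\omega_0\psi.
\end{equation*}
With $z_i=(a_i,x_{i,0})$, formula (\ref{expanded}) reads
\begin{equation*}
\F_0=\frac1{N^2}\sum_{i\ne j}q(z_i,z_j)+\frac1{N^2}\sum_i\pa{a_i^2\gamma(x_{i,0},x_{i,0})-2a_i\psi(x_{i,0})+\int\omega_0\psi}.
\end{equation*}
The second term has $L^1$ norm at most $C_KA^2/N$. The kernel $q$ is symmetric and has zero $\rho$-mean in each variable. The isometry property of double sums off the diagonal thus gives
\begin{equation*}
\EE\Big(\sum_{i\ne j}q(z_i,z_j)\Big)^2=2N(N-1)\,\EE q(z_1,z_2)^2\le C_KA^4N^2.
\end{equation*}
Hence $\EE|\F_0|\le C_KA^2/N$, and the bound on $\eps$ follows.

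Now let $\rho=\rho[\omega_0]$ and fix $t$. Denote by $\omega^{N,\pm}_t$ the positive and negative parts of $\omega^N_t$. Their masses are constant in time, and converge in probability to $\int\omega_0^\pm=\int\omega_t^\pm$. Any subsequence has a further subsequence along which this convergence is almost sure, and along which, by Theorem \ref{thm:main}, $\omega^N_t\to\omega_t$ almost surely in the sense of distributions.

Let $(m^+,m^-)$ be a weak limit point of $(\omega^{N,+}_t,\omega^{N,-}_t)$, as measures on $\bar D$. Then $m^+-m^-=\omega_t$ in $D$, so that $m^\pm\ge\omega_t^\pm$. The masses agree, hence $m^\pm=\omega^\pm_t$. It follows that the empirical measure of the pairs $(a_i,x_{i,t})$ converges in probability to $\rho[\omega_t]$. These pairs are exchangeable, so this is equivalent to the convergence of all $k$-point marginals to $\rho[\omega_t]^{\otimes k}$, by \cite[Chapter I, Proposition 2.2]{sznitman}.
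\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}.]
Here constants may depend on $\rho$ and $\omega$. Since $\omega$ is smooth, for every $\phi\in V$
\begin{equation*}
-\int\omega\,\nabla^\perp\phi\cdot\nabla h=\int h\,\nabla^\perp\phi\cdot\nabla\omega=\brak{\mu,G(\nabla^\perp\phi\cdot\nabla\omega)}.
\end{equation*}
Let $\phi_s$ solve (\ref{adjoint}) with $\phi_t=\phi$. All the terms of (\ref{weakform}) that are linear in $\mu$ then cancel, and we are left with
\begin{equation*}
\brak{\mu_t,\phi}-\brak{\mu_0,S_t\phi}=-\int_0^tQ_s(\nabla^\perp\phi_s)\,ds.
\end{equation*}
By (\ref{qbound}) and (\ref{adjointbound}), uniformly in $t\le T$ and $\norm{\phi}_V\le1$, the right-hand side is bounded in absolute value by
\begin{equation*}
C\int_0^T\pa{\En_s(\omega)+\frac{A^2}N}ds.
\end{equation*}
By (\ref{lipschitzcase}) and Corollary \ref{cor:iid}, the expectation of this quantity is at most $C\log N/N$. Multiplying by $\sqrt N$ gives the first bound in (\ref{cltbound}).

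Dirac masses are uniformly bounded in the Hilbert space $H^2(D)^*$. In that space $\zeta^N_0$ is $N^{-1/2}$ times a sum of $N$ independent, centred, bounded variables. Hence $\EE\norm{\zeta^N_0}_{V^*}^2\le C$. Together with (\ref{adjointbound}) and the first bound in (\ref{cltbound}), this gives the second one.

Finally, for every $t$ and $\phi$,
\begin{equation*}
\brak{\zeta^N_0,S_t\phi}=\frac1{\sqrt N}\sum_{i=1}^N\pa{a_i\,S_t\phi(x_{i,0})-\brak{\omega_0,S_t\phi}}.
\end{equation*}
By the classical central limit theorem, any finite family of such variables converges jointly in law to the corresponding family $\brak{\zeta_0,S_t\phi}=\brak{\zeta_t,\phi}$. By (\ref{cltbound}), the variables $\brak{\zeta^N_t,\phi}$ have the same limit.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bdj} D.~Bresch, M.~Duerinckx, P.-E.~Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

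\bibitem{donati} M.~Donati. Two-dimensional point vortex dynamics in bounded domains: global existence for almost every initial data. \emph{SIAM J. Math. Anal.} 54, 2022.

\bibitem{duerinckx} M.~Duerinckx. Mean-field limits for some Riesz interaction gradient flows. \emph{SIAM J. Math. Anal.} 48, 2016.

\bibitem{durr} D.~D\"urr, M.~Pulvirenti. On the vortex flow in bounded domains. \emph{Comm. Math. Phys.} 85, 1982.

\bibitem{flandoli} F.~Flandoli. Weak vorticity formulation of 2D Euler equations with white noise initial condition. \emph{Comm. Partial Differential Equations} 43, 2018.

\bibitem{fhm} N.~Fournier, M.~Hauray, S.~Mischler. Propagation of chaos for the 2D viscous vortex model. \emph{J. Eur. Math. Soc.} 16, 2014.

\bibitem{godard} L.~Godard-Cadillac. Vortex collapses for the Euler and quasi-geostrophic models. arXiv:2101.11258.

\bibitem{ghl} J.~Goodman, T.~Y.~Hou, J.~Lowengrub. Convergence of the point vortex method for the 2-D Euler equations. \emph{Comm. Pure Appl. Math.} 43, 1990.

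\bibitem{grotto} F.~Grotto. Stationary solutions of damped stochastic 2-dimensional Euler's equation. \emph{Electron. J. Probab.} 25, 2020.

\bibitem{glr} F.~Grotto, E.~Luongo, M.~Romito. Gibbs equilibrium fluctuations of point vortex dynamics. \emph{Ann. Appl. Probab.} 34, 2024.

\bibitem{gunsonpanta} J.~Gunson, L.~S.~Panta. Two-dimensional neutral Coulomb gas. \emph{Comm. Math. Phys.} 52, 1977.

\bibitem{hauray} M.~Hauray. Wasserstein distances for vortices approximation of Euler-type equations. \emph{Math. Models Methods Appl. Sci.} 19, 2009.

\bibitem{jabinwang} P.-E.~Jabin, Z.~Wang. Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. \emph{Invent. Math.} 214, 2018.

\bibitem{kato} T.~Kato. On classical solutions of the two-dimensional non-stationary Euler equation. \emph{Arch. Rational Mech. Anal.} 25, 1967.

\bibitem{lsz} T.~Lebl\'e, S.~Serfaty, O.~Zeitouni. Large deviations for the two-dimensional two-component plasma. \emph{Comm. Math. Phys.} 350, 2017.

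\bibitem{marchioro} C.~Marchioro, M.~Pulvirenti. \emph{Mathematical theory of incompressible nonviscous fluids}. Springer, 1994.

\bibitem{onsager39} L.~Onsager. Electrostatic interaction of molecules. \emph{J. Phys. Chem.} 43, 1939.

\bibitem{onsager49} L.~Onsager. Statistical hydrodynamics. \emph{Nuovo Cimento} 6 (Suppl.), 1949.

\bibitem{rosenzweig} M.~Rosenzweig. Mean-field convergence of point vortices to the incompressible Euler equation with vorticity in $L^\infty$. \emph{Arch. Ration. Mech. Anal.} 243, 2022.

\bibitem{schochet} S.~Schochet. The point-vortex method for periodic weak solutions of the 2-D Euler equations. \emph{Comm. Pure Appl. Math.} 49, 1996.

\bibitem{serfaty} S.~Serfaty. Mean field limit for Coulomb-type flows (with an appendix by M.~Duerinckx and S.~Serfaty). \emph{Duke Math. J.} 169, 2020.

\bibitem{sznitman} A.-S.~Sznitman. Topics in propagation of chaos. In \emph{\'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIX}, Lecture Notes in Math. 1464. Springer, 1991.

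\bibitem{wzz} Z.~Wang, X.~Zhao, R.~Zhu. Gaussian fluctuations for interacting particle systems with singular kernels. \emph{Arch. Ration. Mech. Anal.} 247, 2023.

\bibitem{yudovich} V.~I.~Yudovich. Non-stationary flow of an ideal incompressible liquid. \emph{USSR Comput. Math. Math. Phys.} 3, 1963.

\end{thebibliography}

\end{document}
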